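\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\vnt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\wdb}{w.db}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Higher-Dimensional Amenability]{Koszul Duality and Higher-Dimensional Amenability of $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^*$-algebra is nuclear as soon as its Hochschild cohomology with coefficients in all dual Banach bimodules vanishes in a single positive degree. Hence the weak bidimension of a $C^*$-algebra is either $0$ or $\infty$. The case of degree one is a theorem of Connes. For every non-injective von Neumann algebra we exhibit a non-zero class in each positive degree, with normal dual coefficients. The classes are detected by filtering the bar construction and applying a quantitative form of the Koszul duality between symmetric and exterior algebras. As further applications, we show that the disc algebra and all infinite-dimensional nest algebras have infinite weak bidimension.
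\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Background and Motivation}
A Banach algebra $A$ is amenable, in the sense of Johnson \cite{J}, if $H^1(A,X)=0$ for every dual Banach $A$-bimodule $X$. For $C^*$-algebras this condition is completely understood. Connes \cite{C78} proved that amenable $C^*$-algebras are nuclear, and Haagerup \cite{H83} proved the converse.

The same definition makes sense in any degree: $A$ is $n$-\emph{amenable} if $H^n(A,X)=0$ for every dual Banach bimodule $X$. These conditions become weaker as $n$ grows. The point at which they begin to hold is recorded by the \emph{weak bidimension} $\wdb A$, which is a flat dimension in the exact category of Banach bimodules \cite{Hel}. For general Banach algebras the conditions are different. For instance, the algebra of upper triangular $2\times2$ matrices is $2$-amenable but not amenable. In this paper we settle the following problem.

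\begin{quote}
\emph{Is every $n$-amenable $C^*$-algebra amenable? Equivalently, is the weak bidimension of every non-nuclear $C^*$-algebra infinite?}
\end{quote}

The study of higher-dimensional amenability goes back to Effros and Kishimoto \cite{EK} and to Paterson \cite{P}, who characterised it by the existence of higher virtual diagonals. Selivanov \cite{Sel} investigated the values taken by the weak bidimension. Paterson and Smith \cite{PS} showed that $2$-amenability fails for the nest algebra of an infinite nest. For the bounded cohomology of discrete groups, the analogous dimension cannot be $1$ or $2$, by work of Monod \cite{M} combined with the theorem of Gaboriau and Lyons \cite{GL}. As far as we know, the problem for $C^*$-algebras was open for every $n\ge2$.

Our strategy resembles Kelly's treatment of Koszul duality in exact categories \cite[Section 4]{K}. There, a bar construction in a category of analytic objects is studied in two steps. One first filters it, in such a way that the terms of the differential which involve the coefficients disappear. What remains is then compared with a Koszul dual object, such as the exterior algebra in the case of the symmetric algebra. Much of the work consists in making sure that the filtrations behave well in the exact structure. Homological dimensions of Banach algebras are not considered in \cite{K}. We need analogues of both steps with estimates which are uniform in the length of the filtration. Moreover, a $C^*$-algebra carries no evident filtration, so we have to construct one.

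\subsection*{Outline of Results}
The answer to the problem is positive, with no assumption of separability (Theorem \ref{thm:cstar}).

\begin{thm}
Let $A$ be a $C^*$-algebra and let $n\ge1$. Then $A$ is $n$-amenable if and only if it is nuclear. In particular $\wdb A\in\{0,\infty\}$.
\end{thm}

We deduce this from a statement about von Neumann algebras (Theorem \ref{thm:vn}).

\begin{thm}
Let $M$ be a von Neumann algebra which is not injective. For every $n\ge1$ there is a normal dual $M$-bimodule $X_n$ with $H^n(M,X_n)\neq0$.
\end{thm}

The class is explicit. For a suitable representation of $M$ on a Hilbert space $H$, the bimodule $X_n$ consists of $n$-linear maps $\B(H)^n\to\B(H)$, and the cocycle is
$$\omega_n(a_1,\ldots,a_n)(T_1,\ldots,T_n)=[a_1,T_1]\cdots[a_n,T_n].$$
To detect it, we evaluate it along the path of a random walk in the unitary group of $M$. The path gives rise to a decreasing sequence of positive contractions on $H$, which plays the role of a filtration. Non-injectivity of $M$ provides a spectral gap, and the gap implies that the two outer terms of the Hochschild differential are small for this filtration. Ramsey's theorem then shows that the inner terms are small on the exterior algebra.

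The second half of this argument also applies to triangular algebras, where a filtration is given from the outset. This extends the result of Paterson and Smith to all degrees (Corollary \ref{cor:triangular}).

\begin{thm}
The disc algebra, the algebras $H^\infty$ and $\ell^1(\mathbb{Z}_{\ge0})$, and all infinite-dimensional nest algebras have infinite weak bidimension.
\end{thm}

Several ingredients are borrowed. For $n=1$, our bimodule is a variant of the one used by Bunce and Paschke \cite{BP} in their proof of Connes' theorem. The spectral gap is due to Connes \cite{C76} and Haagerup \cite{H85}. Testing bounded cochains on tuples which lie along a path is suggested by the aligned chains of Bucher and Monod \cite{BM}. Our use of Ramsey's theorem is the one familiar from spreading models \cite{BS}. Finally, we divide one operator by another using the derivative of the operator logarithm, as Beigi and Tomamichel \cite{BT} do in quantum information theory.

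\subsection*{Structure of the Paper}
In Section \ref{sec:bar} we recall Hochschild cohomology and define $X_n$ and $\omega_n$. Section \ref{sec:koszul} contains the quantitative form of symmetric-alternating duality, which is a finite combinatorial statement. In Section \ref{sec:filt} we construct the random filtrations. These are combined in Section \ref{sec:main} to prove the main theorems. Section \ref{sec:examples} gives examples and treats triangular algebras.

\subsection*{Notation and Conventions}
\begin{itemize}
\item Algebras and Hilbert spaces are complex. We write $\B(H)$ for the bounded operators on $H$, and $[a,T]=aT-Ta$.
\item Representations of von Neumann algebras are unital and normal, but need not be faithful. They are omitted from the notation, and $M'$ is the commutant in the given representation.
\item We put $[N]=\{1,\ldots,N\}$, and $[s,t]$ denotes an interval of integers when $s,t\in[N]$. Increasing tuples are strictly increasing. For $\sigma=(t_0,\ldots,t_n)$, the tuple $\partial_i\sigma$ is obtained by deleting $t_i$.
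\item The space of real functions on $[N]$, with the supremum norm, is denoted $V_N$. We write $h_c\in V_N$ for the indicator function of $[c,N]$.
\item All probability spaces are finite, and $\E$ denotes expectation.
\end{itemize}

\section{Bar Constructions for Operator Algebras}\label{sec:bar}

\subsection{Hochschild Cohomology}
Let $A$ be a Banach algebra and $X$ a Banach $A$-bimodule. We denote by $C^n(A,X)$ the space of bounded $n$-linear maps $A^n\to X$, with $C^0(A,X)=X$. For $b\in C^{n-1}(A,X)$ put
\begin{align*}
(\delta b)(a_1,\ldots,a_n)={}&a_1b(a_2,\ldots,a_n)+\sum_{i=1}^{n-1}(-1)^ib(a_1,\ldots,a_ia_{i+1},\ldots,a_n)\\
&+(-1)^nb(a_1,\ldots,a_{n-1})a_n.
\end{align*}
The cohomology of this complex is $H^*(A,X)$. The inner terms of $\delta$ come from the bar construction of $A$, formed with the projective tensor product. The two outer terms are the twisted part of the differential.

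The bimodule $X$ is \textbf{dual} if it is a dual Banach space on which each element of $A$ acts weak$^*$-continuously on both sides.

\begin{defn}
Let $n\ge1$. We say that $A$ is $n$-\textbf{amenable} if $H^n(A,X)=0$ for all dual Banach $A$-bimodules $X$. The \textbf{weak bidimension} $\wdb A$ is the least $d\ge0$ such that $A$ is $(d+1)$-amenable, or $\infty$ if there is no such $d$.
\end{defn}

By dimension shifting, an $n$-amenable algebra is $(n+1)$-amenable \cite{J}.

A unital dual bimodule $X$ over a von Neumann algebra $M$ is \textbf{normal} if, for each $x\in X$, the maps $a\mapsto ax$ and $a\mapsto xa$ are weak$^*$-continuous on $M$. We shall need the following result of Johnson, Kadison, and Ringrose.

\begin{thm}[\cite{JKR}; see also \cite{SS}, Section 3.3]\label{thm:jkr}
Let $A$ be a weak$^*$-dense unital $C^*$-subalgebra of a von Neumann algebra $M$, and let $X$ be a normal dual $M$-bimodule. Then $H^n(A,X)\cong H^n(M,X)$ for all $n\ge1$.
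\end{thm}

\subsection{The Commutator Cocycle}
Let $x:\B(H)^n\to\B(H)$ be an $n$-linear map. If $T_1,\ldots,T_n$ are composable rectangular matrices over $\B(H)$, define the matrix $x^\sharp(T_1,\ldots,T_n)$ by
$$x^\sharp(T_1,\ldots,T_n)_{ij}=\sum_{l_1,\ldots,l_{n-1}}x\bigl((T_1)_{il_1},(T_2)_{l_1l_2},\ldots,(T_n)_{l_{n-1}j}\bigr).$$
The norm $\|x\|_{\cb}$ is the supremum of $\|x^\sharp(T_1,\ldots,T_n)\|$ over all such matrices of norm at most $1$. The maps with $\|x\|_{\cb}<\infty$ form a dual Banach space. The functionals
\begin{equation}\label{eq:predual}
x\longmapsto\rho\bigl(x(T_1,\ldots,T_n)\bigr),\qquad \rho\in\B(H)_*,\quad T_k\in\B(H),
\end{equation}
span a dense subspace of its predual (see \cite{ER}, Chapters 7 and 9).

\begin{defn}\label{defn:X}
Let a von Neumann algebra $M$ be represented on $H$. We denote by $X_n(M,H)$ the space of $n$-linear maps $x:\B(H)^n\to\B(H)$ with $\|x\|_{\cb}<\infty$ such that
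\begin{enumerate}
\item $x(T_1,\ldots,T_n)=0$ whenever some $T_k$ is a scalar, and
\item $x(v^*T_1v,\ldots,v^*T_nv)=v^*x(T_1,\ldots,T_n)v$ for every unitary $v\in M'$.
\end{enumerate}
It is equipped with the norm $\|\cdot\|_{\cb}$ and with the actions
$$(axa')(T_1,\ldots,T_n)=a\,x(T_1,\ldots,T_n)\,a',\qquad a,a'\in M.$$
\end{defn}

\begin{prop}\label{prop:X}
The space $X_n(M,H)$ is a contractive normal dual $M$-bimodule. The formula
$$\omega_n(a_1,\ldots,a_n)(T_1,\ldots,T_n)=[a_1,T_1]\cdots[a_n,T_n]$$
defines a cocycle $\omega_n\in C^n(M,X_n(M,H))$.
\end{prop}

\begin{proof}
Conditions (1) and (2) are weak$^*$-closed. They are preserved by the actions, because $M$ commutes with $M'$, and the actions are contractive. Composition with the action of an element of $M$ preserves the set of functionals \eqref{eq:predual}, so the bimodule is dual. If $\lambda$ is one of these functionals and $x$ is fixed, then $a\mapsto\lambda(ax)$ and $a\mapsto\lambda(xa)$ are normal. By density the same holds for every $\lambda$ in the predual, so the bimodule is normal.

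The map $\omega_n(a_1,\ldots,a_n)$ satisfies (1) and (2). Its matrix version is given by the same formula, with each $a_k$ acting diagonally. Its norm is therefore at most $2^n\|a_1\|\cdots\|a_n\|$. For fixed $T_1,\ldots,T_n$, the cochain $\omega_n$ is the cup product of the derivations $[\,\cdot\,,T_k]$. Hence $\delta\omega_n=0$.
\end{proof}

Complete boundedness will be used only through the next lemma.

\begin{lem}\label{lem:average}
Let $x\in X_n(M,H)$. Let $T_1,\ldots,T_n$ be random contractions on $H$, not assumed independent, and let $T_1^0,\ldots,T_n^0$ be fixed contractions. Suppose that
$$\E\|(T_k-T_k^0)\xi\|^2\le\theta^2\|\xi\|^2$$
for all $k$ and all $\xi\in H$. Then
$$\|\E\,x(T_1,\ldots,T_n)-x(T_1^0,\ldots,T_n^0)\|\le n\theta\|x\|_{\cb}.$$
\end{lem}

\begin{proof}
Put $D_k=T_k-T_k^0$. The difference to be estimated is
$$\sum_{k=1}^n\E\,x(T_1,\ldots,T_{k-1},D_k,T_{k+1}^0,\ldots,T_n^0).$$
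The first term has norm at most $\theta\|x\|_{\cb}$, since $\|\E D_1\|\le\theta$. Let $k\ge2$, and let $p_j$ be the probability of the outcome $j$. The $k$th term is the value of $x^\sharp$ on the following matrices: the row $(\sqrt{p_j}\,T_1(j))_j$, the diagonal matrices with entries $T_l(j)$ for $1<l<k$, the column $(\sqrt{p_j}\,D_k(j))_j$, and the $1\times1$ matrices $T_l^0$ for $l>k$. The column has norm at most $\theta$, and the others have norm at most $1$.
\end{proof}

\section{Symmetric-Alternating Duality with Bounds}\label{sec:koszul}

Let $V$ be a real vector space. Koszul duality identifies the homology of the bar construction of the symmetric algebra on $V$ with the exterior algebra, by means of the map
$$f_1\wedge\cdots\wedge f_n\longmapsto\sum_{\pi\in\Sigma_n}\sgn(\pi)\,f_{\pi(1)}\otimes\cdots\otimes f_{\pi(n)}.$$
We shall test cochains on these tensors, with $V=V_N$. The reason is simple. A function on $[N]$ has $n$ increments along an $(n+1)$-tuple, but only $n-1$ increments along one of its faces. An alternating $n$-linear form which depends only on $n-1$ increments must vanish. The forms that we shall meet depend on more than the increments, and we have to show that a uniform bound is a sufficient substitute.

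\subsection{Local Primitives}

\begin{defn}\label{defn:primitive}
Let $n\ge1$, $K\ge1$, and $\eta\ge0$. A \textbf{local} $(K,\eta)$-\textbf{primitive} of degree $n$ on $[N]$ is a family of real $n$-linear forms $\beta_\tau$ on $V_N$, indexed by the increasing $n$-tuples $\tau$ in $[N]$, with the following properties. For all $\mathbf f=(f_1,\ldots,f_n)$ with $\|f_k\|\le1$:
\begin{enumerate}
\item[(P1)] $|\beta_\tau(\mathbf f)|\le K$;
\item[(P2)] for every increasing tuple $\sigma=(t_0,\ldots,t_n)$,
$$\Bigl|\sum_{i=0}^n(-1)^i\beta_{\partial_i\sigma}(\mathbf f)-\prod_{k=1}^n\bigl(f_k(t_k)-f_k(t_{k-1})\bigr)\Bigr|\le\eta;$$
\item[(P3)] $|\beta_\tau(\mathbf f)|\le\eta$ whenever some $f_k$ is constant on $[\min\tau,\max\tau]$.
\end{enumerate}
\end{defn}

Condition (P3) expresses compatibility with the filtration of $[N]$ by the intervals $[c,N]$. It will remove the two outer faces. The next lemma removes the inner ones.

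\begin{lem}\label{lem:ramsey}
For all $n\ge1$ and $C,\theta>0$ there is an $N$ with the following property. Let $\alpha_\tau$ be alternating $n$-linear forms on $V_N$ of norm at most $C$, indexed by the increasing $n$-tuples in $[N]$. Then there are points
\begin{equation}\label{eq:pattern}
t_0<c_1<t_1<c_2<\cdots<c_n<t_n
\end{equation}
of $[N]$ such that, with $\sigma=(t_0,\ldots,t_n)$,
$$|\alpha_{\partial_i\sigma}(h_{c_1},\ldots,h_{c_n})|\le\theta\qquad(1\le i\le n-1).$$
\end{lem}

\begin{proof}
For $n=1$ we may take $N=3$, so let $n\ge2$. Fix $1\le i\le n-1$. Deleting $t_i$ from \eqref{eq:pattern} leaves a list of $2n$ symbols in which $c_i$ and $c_{i+1}$ are adjacent. Given a subset $Z\subset[N]$ with $2n$ elements, label its elements in increasing order by this list, and put
$$A_i(Z)=\alpha_{(t_0,\ldots,t_{i-1},t_{i+1},\ldots,t_n)}(h_{c_1},\ldots,h_{c_n})\in[-C,C].$$
Let $d=\theta/6$, and choose an integer $L\ge2C/\theta$. Colour $Z$ by the tuple $(\lfloor A_i(Z)/d\rfloor)_{1\le i\le n-1}$. The number of colours is bounded in terms of $n$, $C$, and $\theta$. By Ramsey's theorem, if $N$ is large enough there is a set $Y\subset[N]$ with $2n+3L$ elements, all of whose subsets of size $2n$ have the same colour. On these subsets, any two values of $A_i$ differ by less than $d$.

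Fix $i$, and let $\kappa$ be one of these values. We claim that $|\kappa|\le\theta$. Choose points of $Y$ for all symbols of the list except $c_i$ and $c_{i+1}$, leaving $3L$ points of $Y$ in the gap where these two belong. Inserting two variables in the $i$th and $(i+1)$st arguments defines an alternating bilinear form $G$ on $V_N$ of norm at most $C$. For $a<b$ among the $3L$ points, we have $|G(h_a,h_b)-\kappa|<d$.

Divide the $3L$ points into consecutive triples $a_l<b_l<e_l$, and put $q_l=h_{a_l}-h_{b_l}$ and $q_l'=h_{b_l}-h_{e_l}$. Since $G$ is alternating,
$$G(q_l,q_l')=G(h_{a_l},h_{b_l})-G(h_{a_l},h_{e_l})+G(h_{b_l},h_{e_l}).$$
This differs from $\kappa$ by less than $3d$. The $q_l$ are indicator functions of disjoint intervals, and so are the $q_l'$. Thus, if $\epsilon_1,\ldots,\epsilon_L$ are independent uniform signs,
$$L(|\kappa|-3d)\le\Bigl|\sum_lG(q_l,q_l')\Bigr|=\Bigl|\E\,G\Bigl(\sum_l\epsilon_lq_l,\sum_l\epsilon_lq_l'\Bigr)\Bigr|\le C.$$
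Hence $|\kappa|\le3d+C/L\le\theta$, as claimed. Any $2n+1$ points of $Y$ now have the required property.
\end{proof}

\subsection{The Koszul Obstruction}

\begin{thm}\label{thm:obstruction}
For all $n\ge1$ and $K\ge1$ there is an integer $N(n,K)$ such that, if a local $(K,\eta)$-primitive of degree $n$ exists on $[N(n,K)]$, then $\eta\ge1/(6\,n!)$.
\end{thm}

\begin{proof}
Let $N(n,K)$ be given by Lemma \ref{lem:ramsey} with $C=n!\,K$ and $\theta=1/(2n)$. For a local $(K,\eta)$-primitive $\beta$, put
$$\alpha_\tau(f_1,\ldots,f_n)=\sum_{\pi\in\Sigma_n}\sgn(\pi)\,\beta_\tau(f_{\pi(1)},\ldots,f_{\pi(n)}).$$
Choose points as in the lemma, and let $\mathbf h=(h_{c_1},\ldots,h_{c_n})$. The matrix with entries $h_{c_j}(t_k)-h_{c_j}(t_{k-1})$ is the identity, so (P2) gives
$$\Bigl|\sum_{i=0}^n(-1)^i\alpha_{\partial_i\sigma}(\mathbf h)-1\Bigr|\le n!\,\eta.$$
The function $h_{c_1}$ is constant on $[t_1,t_n]$, and $h_{c_n}$ is constant on $[t_0,t_{n-1}]$. By (P3), the terms with $i=0$ and $i=n$ each have absolute value at most $n!\,\eta$. The remaining terms contribute at most $1/2$. Therefore $1\le3\,n!\,\eta+1/2$.
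\end{proof}

\section{Random Filtrations}\label{sec:filt}

We now attach to a non-injective von Neumann algebra a random unital positive map $T:V_N\to\B(H)$. The contractions $T(h_1)\ge\cdots\ge T(h_N)$ will take the place of a filtration of $H$.

\subsection{Gap Pairs}

\begin{defn}
Let $M$ be a von Neumann algebra. A \textbf{gap pair} for $M$ consists of a representation of $M$ on a Hilbert space $H$, a finitely generated free group $F$, and homomorphisms $u$ and $v$ from $F$ to the unitary groups of $M$ and $M'$ respectively, such that:
\begin{enumerate}
\item[(G1)] for every finite set $Z\subset F$ and every $\theta>0$, there is a unit vector $\xi\in H$ with $\|u(g)^*\xi-v(g)\xi\|\le\theta$ for all $g\in Z$;
\item[(G2)] for every $\varepsilon>0$, there is a finitely supported symmetric probability measure $\mu$ on $F$ with $\|\sum_g\mu(g)\,v(g)\otimes\overline{v(g)}\|\le\varepsilon$ on $H\otimes\overline H$.
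\end{enumerate}
\end{defn}

We recall four facts from the structure theory of von Neumann algebras. Tensor products of operators carry the spatial norm.
\begin{enumerate}
\item[(F1)] If $Q$ is finite and not injective, then there are a non-zero central projection $p\in Q$ and unitaries $w_1,\ldots,w_m$ of $pQ$ with $\|\sum_iw_i\otimes\overline{w_i}\|<m$ (\cite{H85}, Lemma 2.2).
\item[(F2)] Let $P$ be properly infinite, so that $P\cong P\vnt\B(L^2(\R))$. Then $P$ contains a semifinite von Neumann subalgebra $Q$ which is the fixed point algebra of a continuous action of $\R$ on $P$, and $P$ is isomorphic to a crossed product $Q\rtimes\R$. This is Takesaki duality for the modular group (\cite{T}, Chapters X and XII).
\item[(F3)] Injectivity is preserved by crossed products by $\R$, by direct products, and by tensoring with type I factors (\cite{T}, Chapter XV). A semifinite algebra is a direct product of finite corners tensored with type I factors. Hence, if it is not injective, it has a finite corner which is not injective.
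\item[(F4)] Let $M$ act in standard form on $L^2(M)$, with conjugation $J$. Each normal state $\rho$ is the vector state of a unique $\xi_\rho$ in the positive cone. We have $J\xi_\rho=\xi_\rho$, and
$$\|aJaJ\xi_\rho-\xi_\rho\|^2\le\|\rho\circ\Ad a^*-\rho\|$$
for every unitary $a\in M$ (\cite{H75}, Lemma 2.10).
\end{enumerate}

\begin{prop}\label{prop:gap}
Every non-injective von Neumann algebra $M$ admits a gap pair.
\end{prop}

\begin{proof}
We first find a non-zero projection $p\in M$, unitaries $w_1,\ldots,w_m$ of $pMp$ with $\|\sum_iw_i\otimes\overline{w_i}\|<m$, and a state $\psi$ on $pMp$ which is invariant under each $\Ad w_i$.

If the finite summand of $M$ is not injective, apply (F1) to it and let $\psi$ be a tracial state on $pM$. Otherwise the properly infinite summand $P$ is not injective. Let $Q\subset P$ be as in (F2). Averaging the action of $\R$ against an invariant mean gives a conditional expectation $\mathcal E:P\to Q$, which need not be normal. By (F3), the algebra $Q$ is not injective, and it has a finite corner which is not injective. Applying (F1) to this corner gives a finite projection $p\in Q$ and unitaries $w_i$ of $pQp$. We take for $\psi$ the composite of $\mathcal E:pMp\to pQp$ with a tracial state on $pQp$.

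Next we use Day's convexity argument. The state $\psi$ is a weak$^*$ limit of normal states. So $0$ lies in the weak closure of the convex set
$$\bigl\{(\rho\circ\Ad w_i^*-\rho)_{1\le i\le m}\;:\;\rho\text{ a normal state of }pMp\bigr\}\subset\bigl((pMp)_*\bigr)^m,$$
and hence in its norm closure. Regard such a state $\rho$ as a state of $M$ with $\rho(p)=1$, and put $u_i=w_i+1-p$. By (F4), we can choose $\rho$ so that all the norms $\|u_iJu_iJ\xi_\rho-\xi_\rho\|$ are as small as we please.

Let $H=JpJ\,L^2(M)$. This subspace is invariant under $M$ and under the $Ju_iJ$. It contains $\xi_\rho$, since $p\xi_\rho=\xi_\rho=J\xi_\rho$. Let $v_i$ be the restriction of $Ju_iJ$ to $H$. Let $F$ be free on $m$ generators, and let $u$ and $v$ send the generators to the $u_i$ and the $v_i$. We have shown that the unitary representation $g\mapsto u(g)v(g)$ has almost invariant vectors, which is (G1).

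The map $a\mapsto JaJ|_H$ is an injective conjugate-linear $*$-homomorphism on $pMp$. Thus $\|\sum_iv_i\otimes\overline{v_i}\|<m$. Condition (G2) follows on taking high convolution powers of the uniform measure on the generators and their inverses.
\end{proof}

The gap gives an operator analogue of a strictly superharmonic function.

\begin{lem}\label{lem:superharmonic}
Let $(u,v)$ be a gap pair on $H$ and let $\varepsilon>0$. There are a finitely supported symmetric probability measure $\mu$ on $F$, and a positive injective operator $\varphi\in\B(H)$, such that $\Phi(\varphi)\le\varepsilon\varphi$, where
$$\Phi(Y)=\sum_g\mu(g)\,v(g)Yv(g)^*.$$
\end{lem}

\begin{proof}
By (G2), choose $\mu$ so that $\Phi$ has norm at most $\varepsilon/2$ on the Hilbert--Schmidt operators. Since $F$ is countable, $H$ is an orthogonal sum of non-zero separable $v(F)$-invariant subspaces $H_\iota$. On each $H_\iota$ choose a positive injective operator $Y_\iota$ of Hilbert--Schmidt norm $1$, and put
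$$\varphi_\iota=\sum_{j\ge0}\varepsilon^{-j}\Phi^j(Y_\iota).$$
Then $Y_\iota\le\varphi_\iota\le2$ and $\Phi(\varphi_\iota)=\varepsilon(\varphi_\iota-Y_\iota)\le\varepsilon\varphi_\iota$. Take $\varphi=\bigoplus_\iota\varphi_\iota$.
\end{proof}

\subsection{Division by a Positive Operator}
If $P\ge0$ and $-P\le Z\le P$, then
\begin{equation}\label{eq:cs}
|\langle Z\xi,\zeta\rangle|\le\|P^{1/2}\xi\|\,\|P^{1/2}\zeta\|\qquad(\xi,\zeta\in H).
\end{equation}
To see this, write $Z$ as the difference of the positive operators $(P\pm Z)/2$ and use the Cauchy--Schwarz inequality. If $S$ is positive and injective, the spectral theorem gives
\begin{equation}\label{eq:isom}
\int_0^\infty\|S^{1/2}(\lambda+S)^{-1}\xi\|^2\,d\lambda=\|\xi\|^2.
\end{equation}

\begin{defn}
Let $S$ be positive and injective, and let $-cS\le A\le cS$ for some $c>0$. The \textbf{quotient} of $A$ by $S$ is the weak integral
$$\Delta_S(A)=\int_0^\infty(\lambda+S)^{-1}A(\lambda+S)^{-1}\,d\lambda.$$
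\end{defn}

By \eqref{eq:cs} and \eqref{eq:isom}, this is a self-adjoint operator of norm at most $c$. It is linear and positive in $A$, it is compatible with unitary conjugation, and $\Delta_S(S)=1$. The following stability property is our reason for dividing in this way.

\begin{lem}\label{lem:stable}
Let $S$ be positive and injective, and let $-S\le A\le S$. Let $B\ge0$ and $C$ be random operators with $-B\le C\le B$ and $\E B\le\kappa S$. Then, for all $\xi\in H$,
$$\E\,\bigl\|\bigl(\Delta_{S+B}(A+C)-\Delta_S(A)\bigr)\xi\bigr\|^2\le9\kappa\|\xi\|^2.$$
\end{lem}

\begin{proof}
Put $S'=S+B$, $R=(\lambda+S)^{-1}$, and $R'=(\lambda+S')^{-1}$. Since $R'-R=-R'BR$, we have
\begin{equation}\label{eq:three}
R'(A+C)R'-RAR=-R'(A+C)R'BR+R'CR-R'BRAR.
\end{equation}
From $B\le S'$ we get $\|B^{1/2}R'\zeta\|\le\|S'^{1/2}R'\zeta\|$ for $\zeta\in H$, and also $\|S'^{1/2}R'B^{1/2}\|\le1$. Moreover $-S'\le A+C\le S'$. So \eqref{eq:cs} gives
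\begin{align*}
|\langle R'(A+C)R'BR\xi,\zeta\rangle|&\le\|B^{1/2}R\xi\|\,\|S'^{1/2}R'\zeta\|,\\
|\langle R'CR\xi,\zeta\rangle|&\le\|B^{1/2}R\xi\|\,\|S'^{1/2}R'\zeta\|,\\
|\langle R'BRAR\xi,\zeta\rangle|&\le\|B^{1/2}RAR\xi\|\,\|S'^{1/2}R'\zeta\|.
\end{align*}
Let $D=\Delta_{S'}(A+C)-\Delta_S(A)$. Integrate \eqref{eq:three}, apply the Cauchy--Schwarz inequality and \eqref{eq:isom} for $S'$, and take the supremum over unit vectors $\zeta$. This yields
\begin{equation}\label{eq:D}
\|D\xi\|\le2\Bigl(\int_0^\infty\|B^{1/2}R\xi\|^2\,d\lambda\Bigr)^{1/2}+\Bigl(\int_0^\infty\|B^{1/2}RAR\xi\|^2\,d\lambda\Bigr)^{1/2}.
\end{equation}
The vectors $R\xi$ and $RAR\xi$ are not random, and $\E\|B^{1/2}w\|^2\le\kappa\|S^{1/2}w\|^2$ for any fixed vector $w$. Furthermore $\|S^{1/2}RAw\|\le\|S^{1/2}w\|$, because
$$|\langle Aw,RS^{1/2}\zeta\rangle|\le\|S^{1/2}w\|\,\|S^{1/2}RS^{1/2}\zeta\|\le\|S^{1/2}w\|\,\|\zeta\|.$$
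By \eqref{eq:isom}, each of the two integrals in \eqref{eq:D} therefore has expectation at most $\kappa\|\xi\|^2$. The claim follows from Minkowski's inequality.
\end{proof}

\subsection{The Filtration Associated to a Random Walk}\label{subsec:walk}
Fix a gap pair, an integer $N$, and $0<\varepsilon\le1/2$. Let $\mu$ and $\varphi$ be as in Lemma \ref{lem:superharmonic}. Let $\gamma_1,\ldots,\gamma_{N-1}$ be independent random elements of $F$ with law $\mu$. Put
$$g_1=1,\qquad g_{r+1}=g_r\gamma_r,\qquad\varphi_r=v(g_r)\,\varphi\,v(g_r)^*.$$
For $f\in V_N$ we define the random self-adjoint operator
$$T(f)=\Delta_{\varphi_1+\cdots+\varphi_N}\Bigl(\sum_{r=1}^Nf(r)\varphi_r\Bigr).$$
It is linear in $f$, and $\|T(f)\|\le\|f\|$. The next proposition says that, as seen from a segment of the path, $T(f)$ is almost determined by that segment. The estimate does not depend on $N$.

\begin{prop}\label{prop:local}
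Let $I=[s,t]\subset[N]$ with $s\le t$, and let $\E_I$ denote conditional expectation given $\gamma_s,\ldots,\gamma_{t-1}$. For each $f\in V_N$ with $\|f\|\le1$ there is a contraction $T^I(f)$, depending only on $f$ and on $\gamma_s,\ldots,\gamma_{t-1}$, such that:
\begin{enumerate}
\item if $f$ takes the constant value $c$ on $I$, then $T^I(f)=c$;
\item for all $\xi\in H$,
$$\E_I\bigl\|\bigl(v(g_s)^*T(f)v(g_s)-T^I(f)\bigr)\xi\bigr\|^2\le36\varepsilon\|\xi\|^2.$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varphi_r'=v(g_s^{-1}g_r)\,\varphi\,v(g_s^{-1}g_r)^*$, and put
$$S=\sum_{r\in I}\varphi_r',\quad A=\sum_{r\in I}f(r)\varphi_r',\quad B=\sum_{r\notin I}\varphi_r',\quad C=\sum_{r\notin I}f(r)\varphi_r'.$$
Then $v(g_s)^*T(f)v(g_s)=\Delta_{S+B}(A+C)$. The operators $S$ and $A$ are determined by $\gamma_s,\ldots,\gamma_{t-1}$, and $S$ is injective. We define $T^I(f)=\Delta_S(A)$, so that (1) holds.

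For $r>t$ we have $g_s^{-1}g_r=g_s^{-1}g_t\,\gamma_t\cdots\gamma_{r-1}$. Hence
$$\E_I\varphi_r'=v(g_s^{-1}g_t)\,\Phi^{r-t}(\varphi)\,v(g_s^{-1}g_t)^*\le\varepsilon^{r-t}\varphi_t'.$$
For $r<s$ we have $g_s^{-1}g_r=\gamma_{s-1}^{-1}\cdots\gamma_r^{-1}$. Since $\mu$ is symmetric,
$$\E_I\varphi_r'=\Phi^{s-r}(\varphi)\le\varepsilon^{s-r}\varphi_s'.$$
Summing over $r\notin I$ gives
$$\E_IB\le\frac{\varepsilon}{1-\varepsilon}(\varphi_s'+\varphi_t')\le4\varepsilon S.$$
Now (2) is Lemma \ref{lem:stable} with $\kappa=4\varepsilon$.
\end{proof}

\section{Higher-Dimensional Amenability}\label{sec:main}

\subsection{Von Neumann Algebras}
We shall turn a primitive of $\omega_n$ into a local primitive in the sense of Definition \ref{defn:primitive}.

\begin{thm}\label{thm:vn}
Let $M$ be a non-injective von Neumann algebra. There is a representation of $M$ on a Hilbert space $H$ such that, for every $n\ge1$, the class of $\omega_n$ in $H^n(M,X_n(M,H))$ is non-zero.
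\end{thm}

\begin{proof}
Let $(u,v)$ be a gap pair on $H$, as furnished by Proposition \ref{prop:gap}, and write $X=X_n(M,H)$. Suppose that $\omega_n=\delta b$ for some $b\in C^{n-1}(M,X)$.

\emph{Choice of parameters.} Put $K=\max(1,\|b\|)$, and let $N=N(n,K)$ be as in Theorem \ref{thm:obstruction}. Choose $0<\varepsilon\le1/2$ so small that the numbers
$$\theta=6\sqrt\varepsilon,\qquad\eta=3n2^nK\theta$$
satisfy $\eta<1/(6\,n!)$. Form the random elements $g_r$ and the map $T$ of Subsection \ref{subsec:walk}. The $g_r$ take only finitely many values. By (G1) there is a unit vector $\xi$, not random, such that
\begin{equation}\label{eq:xi}
\|u(g_r)^*\xi-v(g_r)\xi\|\le\theta
\end{equation}
for all $r$ and all outcomes.

\emph{Construction of the local primitive.} For $c\in C^m(M,X)$ and $y_0,\ldots,y_m\in F$, put
$$\tilde c(y_0,\ldots,y_m)=u(y_0)\,c\bigl(u(y_0^{-1}y_1),\ldots,u(y_{m-1}^{-1}y_m)\bigr)\,u(y_m)^*\in X.$$
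The equation $\omega_n=\delta b$ gives
\begin{equation}\label{eq:hom}
\tilde\omega_n(y_0,\ldots,y_n)=\sum_{i=0}^n(-1)^i\,\tilde b\bigl(\partial_i(y_0,\ldots,y_n)\bigr).
\end{equation}
Inserting $u(y_k)^*u(y_k)$ between consecutive commutators, we also find
\begin{equation}\label{eq:prod}
\tilde\omega_n(y_0,\ldots,y_n)(T_1,\ldots,T_n)=\prod_{k=1}^n\bigl(u(y_k)T_ku(y_k)^*-u(y_{k-1})T_ku(y_{k-1})^*\bigr),
\end{equation}
where the factors are written in increasing order of $k$. For an increasing tuple $\tau=(t_1,\ldots,t_n)$ in $[N]$, define
$$\beta_\tau(f_1,\ldots,f_n)=\re\,\E\,\bigl\langle\tilde b(g_{t_1},\ldots,g_{t_n})\bigl(T(f_1),\ldots,T(f_n)\bigr)\xi,\xi\bigr\rangle.$$
We claim that $\beta$ is a local $(K,\eta)$-primitive. Let $\|f_k\|\le1$ for all $k$. Condition (P1) holds because $\tilde b$ takes values of norm at most $K$.

\emph{Verification of} (P2). Let $\|f\|\le1$ and $r\in[N]$. By \eqref{eq:xi},
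\begin{align*}
\|(u(g_r)T(f)u(g_r)^*-f(r))\xi\|&=\|(T(f)-f(r))u(g_r)^*\xi\|\\
&\le\|(v(g_r)^*T(f)v(g_r)-f(r))\xi\|+2\theta.
\end{align*}
By Proposition \ref{prop:local} with $I=\{r\}$, the expectation of this quantity is at most $3\theta$.

Let $\sigma=(t_0,\ldots,t_n)$ be increasing. Let $D_k$ be the $k$th factor of \eqref{eq:prod} for $y_j=g_{t_j}$ and $T_j=T(f_j)$, and put $d_k=f_k(t_k)-f_k(t_{k-1})$. Then $\|D_k\|\le2$, $|d_k|\le2$, and $\E\|(D_k-d_k)\xi\|\le6\theta$. We have
$$D_1\cdots D_n\xi-d_1\cdots d_n\xi=\sum_{k=1}^nd_{k+1}\cdots d_n\,D_1\cdots D_{k-1}(D_k-d_k)\xi.$$
It follows that
$$|\E\langle D_1\cdots D_n\xi,\xi\rangle-d_1\cdots d_n|\le n2^{n-1}\cdot6\theta\le\eta.$$
By \eqref{eq:hom} and \eqref{eq:prod}, the real part of $\E\langle D_1\cdots D_n\xi,\xi\rangle$ is $\sum_i(-1)^i\beta_{\partial_i\sigma}(f_1,\ldots,f_n)$. This proves (P2).

\emph{Verification of} (P3). Let $\tau=(t_1,\ldots,t_n)$, and suppose that some $f_k$ is constant on $I=[t_1,t_n]$. Put $g=g_{t_1}$ and
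$$x=\tilde b(g^{-1}g_{t_1},\ldots,g^{-1}g_{t_n}).$$
Then $\|x\|_{\cb}\le K$ and $\tilde b(g_{t_1},\ldots,g_{t_n})=u(g)\,x\,u(g)^*$. Moreover, $x$ depends only on the $\gamma_r$ with $t_1\le r<t_n$. The inner product in the definition of $\beta_\tau$ equals
$$\bigl\langle x\bigl(T(f_1),\ldots,T(f_n)\bigr)u(g)^*\xi,\,u(g)^*\xi\bigr\rangle.$$
By \eqref{eq:xi}, replacing $u(g)^*\xi$ with $v(g)\xi$ in both places changes this by at most $2K\theta$. By Definition \ref{defn:X} (2), the result is
$$\langle x(T_1',\ldots,T_n')\xi,\xi\rangle,\qquad\text{where }T_j'=v(g)^*T(f_j)v(g).$$
Now condition on the $\gamma_r$ with $t_1\le r<t_n$. This fixes $x$ and all the $T^I(f_j)$. Proposition \ref{prop:local} (2) and Lemma \ref{lem:average} give
$$\bigl\|\E_I\,x(T_1',\ldots,T_n')-x\bigl(T^I(f_1),\ldots,T^I(f_n)\bigr)\bigr\|\le nK\theta.$$
The operator $T^I(f_k)$ is a scalar by Proposition \ref{prop:local} (1). So the second term vanishes, by Definition \ref{defn:X} (1). Therefore
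$$|\beta_\tau(f_1,\ldots,f_n)|\le(n+2)K\theta\le\eta,$$
which is (P3).

We have constructed a local $(K,\eta)$-primitive on $[N(n,K)]$ with $\eta<1/(6\,n!)$. This contradicts Theorem \ref{thm:obstruction}.
\end{proof}

\begin{rem}
The hypothetical primitive $b$ was only assumed to be bounded. Its values are completely bounded maps, but no normality or complete boundedness of $b$ itself was used.
\end{rem}

\subsection{$C^*$-Algebras}

\begin{thm}\label{thm:cstar}
For a $C^*$-algebra $A$ the following are equivalent.
\begin{enumerate}
\item $A$ is nuclear.
\item $A$ is $n$-amenable for every $n\ge1$.
\item $A$ is $n$-amenable for some $n\ge1$.
\end{enumerate}
Thus $\wdb A=0$ if $A$ is nuclear, and $\wdb A=\infty$ otherwise.
\end{thm}

\begin{proof}
Nuclear $C^*$-algebras are amenable \cite{H83}, so (1) implies (2) by dimension shifting. Clearly (2) implies (3).

Suppose that $A$ is not nuclear, and let $n\ge1$. A $C^*$-algebra is nuclear precisely when its bidual is injective (see \cite{BO}, Section 9.3), so $M=A^{**}$ is not injective. By Theorem \ref{thm:vn} and Proposition \ref{prop:X}, there is a normal dual $M$-bimodule $X$ with $H^n(M,X)\neq0$. Let $A_1=A+\mathbb C1\subset M$. Theorem \ref{thm:jkr} gives $H^n(A_1,X)\neq0$. If $A$ is unital then $A_1=A$. If not, then $C^*(A,X)$ is the complex of normalised cochains on $A_1$, so that $H^n(A,X)\cong H^n(A_1,X)$. In either case $A$ is not $n$-amenable. Hence (3) implies (1).
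\end{proof}

\section{Examples, Applications, and Further Directions}\label{sec:examples}

\subsection{Self-Adjoint Examples}
The full and reduced $C^*$-algebras of a discrete group are nuclear precisely when the group is amenable. A von Neumann algebra is nuclear as a $C^*$-algebra precisely when it is a finite direct sum of matrix algebras over commutative von Neumann algebras. For both facts see \cite{BO}, Chapter 2. Theorem \ref{thm:cstar} therefore gives the following.

\begin{cor}\label{cor:examples}
\begin{enumerate}
\item If $\Gamma$ is a non-amenable discrete group, then $\wdb C^*(\Gamma)=\wdb C_r^*(\Gamma)=\infty$.
\item A von Neumann algebra has finite weak bidimension if and only if it is a finite direct sum of matrix algebras over commutative von Neumann algebras. In particular, $\wdb\B(H)=\infty$ when $H$ is infinite-dimensional.
\end{enumerate}
\end{cor}

\subsection{Triangular Algebras}
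When an algebra preserves a genuine filtration of a Hilbert space, Theorem \ref{thm:obstruction} can be applied with $\eta=0$.

\begin{defn}
Let $A$ be a Banach algebra. A \textbf{triangular system of length} $N$ for $A$ consists of a contractive homomorphism $\pi:A\to\B(H)$, mutually orthogonal projections $Q_1,\ldots,Q_N$ with sum $1$, unit vectors $e_t\in Q_tH$, and elements $a_{st}\in A$ of norm at most $1$ for $s<t$, such that:
\begin{enumerate}
\item $Q_s\pi(a)Q_t=0$ for all $a\in A$ and all $s>t$;
\item $a_{rs}a_{st}=a_{rt}$ for $r<s<t$, and $\pi(a_{st})e_t=e_s$ for $s<t$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:triangular}
If $A$ admits triangular systems of every length, then $\wdb A=\infty$.
\end{thm}

\begin{proof}
Fix $n\ge1$ and a triangular system of length $N$, and put $T(f)=\sum_tf(t)Q_t$ for $f\in V_N$. Let $Y_N$ be the space of real $n$-linear maps $y:V_N^n\to\B(H)$, with the usual norm, such that
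$$Q_s\,y(f_1,\ldots,f_n)\,Q_t=0$$
whenever $s>t$, and whenever $s\le t$ and some $f_k$ is constant on $[s,t]$. This condition is weak$^*$-closed. By triangularity, it is preserved by left and right multiplication by $\pi(A)$. So $Y_N$ is a contractive dual $A$-bimodule.

We have $Q_s[\pi(a),T(f)]Q_t=(f(t)-f(s))\,Q_s\pi(a)Q_t$. It follows that
$$\omega^N(a_1,\ldots,a_n)(f_1,\ldots,f_n)=[\pi(a_1),T(f_1)]\cdots[\pi(a_n),T(f_n)]$$
takes values in $Y_N$. It is a cocycle of norm at most $2^n$.

Suppose that $\omega^N=\delta b$ with $\|b\|\le K$ and $K\ge1$. For an increasing tuple $\tau=(t_1,\ldots,t_n)$, put
$$\beta_\tau(\mathbf f)=\re\,\langle b(a_{t_1t_2},\ldots,a_{t_{n-1}t_n})(\mathbf f)\,e_{t_n},e_{t_1}\rangle.$$
Then (P1) holds, and (P3) holds with $\eta=0$ by the definition of $Y_N$. Since $\pi(a_{st})$ is a contraction sending $e_t$ to $e_s$, we have $\pi(a_{st})^*e_s=e_t$. We also have $[\pi(a_{st}),T(f)]e_t=(f(t)-f(s))e_s$. Evaluate the equation $\omega^N=\delta b$ at $(a_{t_0t_1},\ldots,a_{t_{n-1}t_n})$ and $\mathbf f$, apply it to $e_{t_n}$, and pair with $e_{t_0}$. This gives (P2) with $\eta=0$. By Theorem \ref{thm:obstruction}, we cannot have $N=N(n,K)$.

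Finally, let $Y$ be the $\ell^\infty$-product of the $Y_N$ over all $N$. This is a dual $A$-bimodule, and $(\omega^N)_N$ is a cocycle with values in $Y$. A primitive of norm at most $K$ would project to one for $\omega^{N(n,K)}$. Hence $H^n(A,Y)\neq0$.
\end{proof}

\begin{cor}\label{cor:triangular}
The disc algebra, $H^\infty$, the convolution algebra $\ell^1(\mathbb Z_{\ge0})$, and every infinite-dimensional nest algebra have infinite weak bidimension.
\end{cor}

\begin{proof}
Regard the first three as algebras of power series in $z$. Let $z$ act on $\mathbb C^N$ by $ze_t=e_{t-1}$ and $ze_1=0$. The resulting homomorphism is contractive by von Neumann's inequality. The coordinate projections and the elements $a_{st}=z^{t-s}$ form a triangular system.

Let $A$ be the algebra of an infinite nest. Choose projections $0=P_0<P_1<\cdots<P_N=1$ in the nest, put $Q_t=P_t-P_{t-1}$, and choose unit vectors $e_t$ in the range of $Q_t$. For $s<t$ the rank one operator $a_{st}=\langle\,\cdot\,,e_t\rangle e_s$ belongs to $A$, and we again have a triangular system.

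If the nest is finite and $A$ is infinite-dimensional, then some atom $Q$ of the nest has infinite rank. The homomorphism $A\to\B(QH)$ given by $a\mapsto QaQ$ is split by the inclusion. So pullback along it is injective on cohomology, and the claim follows from Corollary \ref{cor:examples}.
\end{proof}

\subsection{Further Directions}
The bimodules $X_n(M,H)$ were designed to carry the cocycles $\omega_n$. Our argument gives no information about cohomology with prescribed coefficients such as $M$ or $\B(H)$. It would be interesting to know whether $n$-amenability is detected by a more familiar bimodule.

There is also a quantitative question. The proof of Theorem \ref{thm:triangular} shows that, for the algebra of upper triangular $N\times N$ matrices, the norms of primitives of $\omega^N$ cannot remain bounded as $N$ grows. The rate obtained from Ramsey's theorem is very slow, and we do not know the true order of growth.

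\end{document}
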